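\documentclass[reqno,11pt]{amsart}
\usepackage[margin=25truemm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{pf}{Proof}
\def\CC{{\mathbb C}}
\def\KK{{\mathbb K}}
\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\A{{\mathcal A}}
\def\B{{\mathcal B}}
\def\D{{\mathcal D}}
\def\O{{\mathcal O}}
\def\cS{{\mathcal S}}
\def\p{{\partial}}
\def\Hom{{\rm Hom}}
\def\lct{{\rm lct}}
\def\uS{\overline{{\mathcal S}{\rm dim}}\,}
\def\lS{\underline{{\mathcal S}{\rm dim}}\,}
\begin{document}
\title{Serre dimension and the Frobenius manifold\\ for an isolated singularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

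\begin{abstract}
For an arbitrary isolated hypersurface singularity $f$ in $n$ variables, we show that the
Serre functor of the Fukaya--Seidel category has zero entropy and that the upper Serre
dimension is at most $n-2\,\lct(f)$, where $\lct(f)$ is the log canonical threshold.
If $f$ is not log canonical and the coefficient field has characteristic two, we prove equality.
In this case the dimension of Saito's Frobenius manifold is the upper Serre dimension,
and hence is a derived invariant. No homogeneity or non-degeneracy of $f$ is assumed.
\end{abstract}
\maketitle

\section{Introduction}

The base space of a universal unfolding of an isolated hypersurface singularity
$f:(\CC^n,0)\longrightarrow(\CC,0)$ carries a Frobenius structure in the sense of
Dubrovin \cite{D}, by the theory of primitive forms of K.~Saito \cite{SaK} and M.~Saito \cite{SaM}.
Its most basic invariant after the rank is the {\it dimension} $\hat c_f=n-2\alpha_1$, where
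$\alpha_1$ is the minimal exponent of $f$. This number comes from Hodge theory.
The monodromy on homology sees the exponents only modulo integers.

On the other hand, the vanishing cycles of $f$ define a triangulated category $\D_f$ with a
full exceptional collection, the Fukaya--Seidel category \cite{Se3}. Mirror symmetry suggests
that the Frobenius structure can be recovered from this category, so one first asks how to
recover $\hat c_f$. A natural candidate is the upper Serre dimension, studied by
Elagin--Lunts \cite{EL} and Kikuta--Ouchi--Takahashi \cite{KOT}. For weighted homogeneous $f$,
the agreement of the two numbers reflects the fact that a power of the monodromy acts on compact
graded Lagrangians by a translation, as found by Seidel \cite{Se1}. In general there is no such
periodicity. Moreover, Nakago--Shiraishi--Takahashi \cite{NST} recently showed that for the
nodal quiver, which comes from the Weierstrass $\wp$-function, the Frobenius structure has
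dimension $1$ while the upper Serre dimension is $2$. They left the relation between the two
dimensions as an open problem.

In this paper we study this relation for arbitrary isolated singularities. Our main result,
Theorem~\ref{thm: main}, says that
\[
\uS\D_f\le n-2\,\lct(f)\quad\text{for every }f,\qquad\quad
\uS\D_f=\hat c_f\quad\text{if }\alpha_1<1,
\]
and that the entropy function of the Serre functor is linear on each half-line.
The hypothesis $\alpha_1<1$ means that $f$ is not log canonical. It holds for every plane curve
singularity other than the node, and whenever the multiplicity of $f$ exceeds $n$.
It follows that, for fixed $n$, the category $\D_f$ determines the log canonical threshold of
every isolated singularity.

The result has two limitations. We do not prove the equality $\uS\D_f=\hat c_f$ when
$\alpha_1\ge 1$, except for suspensions of the cases above. Also, while the inequality holds
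over any field, the equality is proved in characteristic two, because we quote an exact
sequence in fixed point Floer cohomology with $\ZZ/2\ZZ$-coefficients.

The closest earlier work is that of McLean \cite{Mc}, who expressed $\lct(f)$ through the fixed
point Floer cohomology of the iterates of the monodromy. His theorem is an essential input for
our lower bound. That log discrepancies govern the indices of periodic points also appears in
the work of Fern\'andez de Bobadilla--Pe\l ka \cite{BP}. For the Serre functor we have to control
all trajectories, periodic or not, and to pass from the Milnor fiber to $\D_f$.
On the categorical side, Serre dimensions were computed by Chang--Elagin--Schroll \cite{CES} for
surfaces with stops, and by Kuznetsov--Perry \cite{KP} for residual categories of complete
intersections. Our comparison of the Serre functor with a twist functor is in the spirit of \cite{KP}.

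The contents of this paper are as follows.
In Section~\ref{sec: prelim}, we fix conventions on exponents, Serre dimensions and
Fukaya--Seidel categories.

In Section~\ref{sec: rotation}, we represent the monodromy by parallel transport for a K\"ahler
metric of Poincar\'e type on a log resolution. For this metric the transport is almost an
isometry. It rotates the phase of every Lagrangian plane at a speed which is, up to a small
error, a convex combination of ratios of log discrepancies to multiplicities, minus one.
This bounds both the degrees and the dimensions of the Floer cohomology groups of iterated
vanishing cycles.

In Section~\ref{sec: Serre}, we transfer these bounds to the Serre functor. They leave one
unwanted possibility, that the upper Serre dimension is $n$, which we exclude by comparing $f$
with its suspension. We then prove the lower bound and the main theorem, and return to the
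nodal quiver. The local computation needed in Section~\ref{sec: rotation} is given in
Section~\ref{sec: appendix}.

\section{Preliminaries}\label{sec: prelim}

\subsection{Exponents and the log canonical threshold}
Let $f\in\CC[x_1,\dots,x_n]$, $n\ge2$, have an isolated critical point at the origin with
$f(0)=0$ and Milnor number $\mu$. Set $d:=n-1$ and $dx:=dx_1\wedge\dots\wedge dx_n$.
Let $0<\alpha_1\le\dots\le\alpha_\mu=n-\alpha_1$ be the exponents of $f$.
A primitive form with the minimal exponent $\alpha_1$ gives a Frobenius structure of rank $\mu$
and dimension
\[
\hat c_f:=\alpha_\mu-\alpha_1=n-2\alpha_1,
\]
see \cite[Section~11]{He}.

Fix a closed Milnor ball $B$. Choose a log resolution $\pi:Y\longrightarrow\CC^n$ of $f$ over a
neighborhood of $B$, obtained by blowing up smooth centers over the origin.
Let $E_0$ be the strict transform of $f^{-1}(0)$, which is smooth but possibly disconnected, and
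let $E_1,\dots,E_r$ be the exceptional divisors. Set $g:=f\circ\pi$ and write
\[
{\rm div}(g)=\sum_{i=0}^rN_iE_i,\qquad {\rm div}(\pi^*dx)=\sum_{i=0}^r(A_i-1)E_i,
\qquad c_-:=\min_{0\le i\le r}\frac{A_i}{N_i},\qquad c_+:=\max_{0\le i\le r}\frac{A_i}{N_i}.
\]
Since $A_0=N_0=1$, we have $0<c_-\le1\le c_+$. The number $c_-$ is the log canonical threshold,
and by Varchenko's theorem (see \cite[Section~9]{Ko})
\begin{equation}\label{eq: lct}
c_-=\lct(f)=\min\{\alpha_1,1\}.
\end{equation}

\subsection{Serre dimension}
Fix a field $\KK$. For a finite dimensional graded $\KK$-vector space $H$, denote by $\inf H$
and $\sup H$ the lowest and the highest degree in which it is nonzero, with $\inf0=+\infty$ and
$\sup0=-\infty$.

\begin{defn}[{\cite{DHKK}, \cite[Definition~2.4]{KOT}}]
Let $\D\ne0$ be a smooth and proper $\KK$-linear triangulated category with the Serre functor
$\cS$ and a split generator $G$. The {\it entropy} of $\cS$ is the function
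\[
h_t(\cS):=\lim_{m\to\infty}\frac1m\log\sum_{k\in\ZZ}\dim\Hom_\D(G,\cS^mG[k])\,e^{-kt},\qquad t\in\RR.
\]
The {\it upper} and {\it lower Serre dimensions} $\uS\D$ and $\lS\D$ are the limits of
$h_t(\cS)/t$ as $t\to+\infty$ and $t\to-\infty$, respectively.
\end{defn}
The limit defining $h_t(\cS)$ exists and does not depend on $G$ \cite[Section~2]{DHKK}.

\begin{lem}\label{lem: linear}
Suppose that $h_0(\cS)=0$. Then $h_t(\cS)=t\cdot\uS\D$ for $t\ge0$, $h_t(\cS)=t\cdot\lS\D$ for
$t\le0$, and
\[
\uS\D=-\lim_{m\to\infty}\frac{\inf\Hom_\D^*(G,\cS^mG)}m,\qquad
\lS\D=-\lim_{m\to\infty}\frac{\sup\Hom_\D^*(G,\cS^mG)}m.
\]
\end{lem}
\begin{pf}
For $H\ne0$ and $t>0$, the sum $\sum_k\dim H^k e^{-kt}$ lies between $e^{-t\inf H}$ and
$\dim H\cdot e^{-t\inf H}$. For $t<0$ the same holds with $\sup H$.
Apply this to $H=\Hom^*_\D(G,\cS^mG)$, whose dimension grows subexponentially.
\qed\end{pf}

\subsection{Fukaya--Seidel category}
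We follow the conventions of \cite{Se3}. The Milnor fiber $M$ of $f$ is a Liouville domain of
real dimension $2d$, with the complex volume form $\Omega:=dx/df$.
The {\it phase} of a Lagrangian plane $\Lambda$ with a real basis $v_1,\dots,v_d$ is
\[
\vartheta(\Lambda):=\frac1{2\pi}\arg\left(\Omega(v_1,\dots,v_d)^2\right)\in\RR/\ZZ.
\]
A grading of a Lagrangian submanifold $L$ is a real lift $\vartheta_L$ of its phase, and $L[1]$
has the grading $\vartheta_L-1$. A transverse intersection point $x$, regarded as a generator of
the Floer complex $CF^*(L_0,L_1)$, satisfies
\begin{equation}\label{eq: index}
0\le\deg x-\left(\vartheta_{L_1}(x)-\vartheta_{L_0}(x)\right)\le d,
\end{equation}
see \cite[Section~11]{Se3}. Homotopic phase functions differ by a bounded function, which will
never affect our estimates.

Let $(V_1,\dots,V_\mu)$ be a distinguished basis of graded vanishing cycles of a Morsification
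of $f$, and set $V:=V_1\oplus\dots\oplus V_\mu$. Let $\B$ be the full $A_\infty$-subcategory of
the Fukaya category of $M$ with these objects. Let $\A\subset\B$ be the directed subcategory,
which keeps the identities and the morphisms from $V_i$ to $V_j$ for $i<j$.

\begin{defn}
The {\it Fukaya--Seidel category} of $f$ is the derived category $\D_f:=\D^b\A$.
\end{defn}
It is smooth and proper, and does not depend on the choices up to equivalence. The objects of
$\A$ form a full exceptional collection, whose direct sum is denoted by $G$.

Let $\phi$ be the symplectic monodromy of $f$, an exact symplectomorphism of $M$ which is the
identity near $\p M$. Denote by $\phi^\#(\Lambda)$ the continuous real lift of
$\vartheta(D\phi(\Lambda))-\vartheta(\Lambda)$ which vanishes near $\p M$. Then $\phi$ acts on
graded Lagrangians by $\vartheta_{\phi(L)}(\phi(x))=\vartheta_L(x)+\phi^\#(T_xL)$.
Dehn twists $\tau_{V_i}$ are graded in the same way.

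\begin{prop}[Seidel]\label{prop: Seidel}
The following hold.
\begin{enumerate}
\item {\rm\cite[Section~16]{Se3}} The monodromy $\phi$ is isotopic to
$\tau_{V_1}\circ\dots\circ\tau_{V_\mu}$ through exact symplectomorphisms which are the identity
near $\p M$.
\item {\rm\cite[Corollary~17.17]{Se3}} For a closed exact graded Lagrangian brane $L$, the object
$\tau_{V_i}(L)$ is isomorphic to
$T_{V_i}(L):={\rm Cone}(CF^*(V_i,L)\otimes V_i\longrightarrow L)$.
\item {\rm\cite[Proposition~5.1]{Se4}} The $\A$-bimodule $\B/\A$ is quasi-isomorphic to
$\A^\vee[-d]$, where $\A^\vee$ is the linear dual of the diagonal bimodule.
\end{enumerate}
\end{prop}

For $m\ge0$, set
\begin{equation}\label{eq: HK}
H_m:=\Hom^*_{\D_f}(G,\cS^mG)[-nm],\qquad K_m:=HF^*(V,\phi^mV)[-2m].
\end{equation}
The spaces $K_m$ are unchanged by exact isotopies and by deformations of the Liouville
structure. Therefore, we are free to choose a convenient model for $(M,\phi)$.

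\section{Rotation of the monodromy}\label{sec: rotation}

\subsection{K\"ahler metric of Poincar\'e type}
Let $s_i$ be the canonical section of $\O(E_i)$. Choose Hermitian metrics on these line bundles
such that $\ell_i:=-\log|s_i|^2\ge2$ over $B$, and such that $|s_1|,\dots,|s_r|$ and $|s_0|/|f|$
are constant near $\p B$. There are positive integers $b_i$ for which $-\sum_{i=1}^rb_iE_i$ is
$\pi$-ample. We may assume that its metric has positive curvature near $\pi^{-1}(0)$.
Then, for a small $\varepsilon>0$, the form $\sqrt{-1}\p\overline\p\rho_0$ with
\[
\rho_0:=|x|^2-\varepsilon\sum_{i=1}^rb_i\ell_i
\]
extends to a K\"ahler form $\omega_0$ on $\pi^{-1}(B)$.
Following Carlson--Griffiths \cite{CG}, set
\[
\rho:=\rho_0-\kappa\sum_{i=0}^r\log\ell_i,\qquad \omega:=\sqrt{-1}\p\overline\p\rho .
\]
The forms $\p\overline\p\ell_i$ extend smoothly to $\pi^{-1}(B)$. Hence, for a small
$\kappa>0$ which we fix from now on, we have
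\begin{equation}\label{eq: positivity}
\omega\ \ge\ \frac12\omega_0+\kappa\sum_{i=0}^r\sqrt{-1}\,\frac{\p\ell_i\wedge\overline\p\ell_i}{\ell_i^2}
\qquad\text{on }\ \pi^{-1}(B)\setminus g^{-1}(0).
\end{equation}
Near $\p B$ the difference $\rho-|x|^2$ is a function of $|f|$. Thus the linear interpolation
between the strictly plurisubharmonic functions $|x|^2$ and $\rho$ deforms the standard Liouville
structures on the Milnor fibers to those defined by $\rho$, without changing them near the boundary.

For a small $\delta>0$, consider the family of fibers
$M_\theta:=B\cap f^{-1}(\delta e^{\sqrt{-1}\theta})$, $\theta\in\RR/2\pi\ZZ$.
The horizontal lift of $\p/\p\theta$ with respect to $\omega$ is the real vector field $X$ whose
$(1,0)$-part is
\begin{equation}\label{eq: Z}
Z=\sqrt{-1}\,\frac{\xi^\sharp}{|\xi|^2},\qquad \xi:=d\log g,
\end{equation}
where $\beta(\xi^\sharp)=\langle\beta,\xi\rangle$ for all $(1,0)$-forms $\beta$.
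Its flow preserves the symplectic forms on the fibers.

\begin{lem}\label{lem: local}
Let $v$ be a nonzero tangent vector to $M_\theta$, and $v_1,\dots,v_d$ a basis of a Lagrangian
plane tangent to $M_\theta$. Transport them by the linearized flow of $X$. Then
\begin{gather}
\frac d{d\theta}\log|v|_\omega=O\left(\frac1{|\log\delta|}\right),\label{eq: norm}\\
\frac d{d\theta}\arg\Omega(v_1,\dots,v_d)=\sum_{i=0}^rw_i\frac{A_i}{N_i}-1+O\left(\frac1{|\log\delta|}\right)
\label{eq: speed}
\end{gather}
for some $w_i\ge0$, depending on the point, with $\sum_iw_i=1$.
The error terms are uniform in the point and in the vectors.
\end{lem}
\begin{pf}
This is a computation in logarithmic coordinates, given in Section~\ref{sec: appendix}.
\qed\end{pf}

\begin{prop}\label{prop: rotation}
For every $\eta>0$, there are a model $(M,\phi)$ of the Milnor fiber and the monodromy, and a
Riemannian metric on $M$, such that $\|D\phi\|\le e^\eta$ at every point and
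\[
2(c_--1-\eta)\ \le\ \phi^\#(\Lambda)\ \le\ 2(c_+-1+\eta)
\]
for every Lagrangian plane $\Lambda$.
\end{prop}
\begin{pf}
We first make the connection trivial near the boundary in the usual way.
Choose a collar $U$ of the boundary of $B\cap f^{-1}(0)$, contained in the region where
$\rho-|x|^2$ is a function of $|f|$. Choose also a smooth trivialization of $f$ near $U$ which
respects $\p B$. It identifies a collar of $\bigcup_\theta M_\theta$ with $U\times S^1$.

Let $\lambda$ be the standard Liouville form of $\CC^n$ pulled back to $U\times S^1$.
On this collar it differs from the primitive of $\omega$ defined by $\rho$ by a constant multiple
of $d\theta$. We subtract this multiple globally, which does not change the connection.
As $\delta\to0$, the form $\lambda$ converges in $C^\infty$ to the pullback $\lambda_U$ of the
Liouville form of $U$. Replace $\lambda$ by $\lambda+\chi(\lambda_U-\lambda)$, where $\chi$ is a
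fixed function on $U$, equal to $1$ near the outer boundary and to $0$ near the inner one.
The new horizontal lift is $\p/\p\theta$ near $\p B$, and converges to $\p/\p\theta$ in
$C^\infty$ on the whole collar. Its flow for time $2\pi$ is a model $\phi$ of the monodromy on
$M:=M_0$.

On the collar, the fiberwise metrics and volume forms converge to those of $U$. Hence the
left-hand sides of \eqref{eq: norm} and \eqref{eq: speed} tend to zero uniformly there.
Note that $0\in[c_--1,c_+-1]$. Together with Lemma~\ref{lem: local}, this shows that for small
$\delta$ we have everywhere
\[
\left|\frac d{d\theta}\log|v|_\omega\right|\le\frac\eta{2\pi},\qquad
c_--1-\eta\le\frac d{d\theta}\arg\Omega(v_1,\dots,v_d)\le c_+-1+\eta.
\]
The integral of $\frac1\pi\frac d{d\theta}\arg\Omega(v_1,\dots,v_d)$ over $[0,2\pi]$ is a
continuous lift of the change of phase. Near $\p M$ it is an integer and is small, so it
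vanishes there. Therefore it is $\phi^\#$, and the statement follows by integration.
\qed\end{pf}

\subsection{Floer cohomology of iterated vanishing cycles}

\begin{cor}\label{cor: K}
For every $\eta>0$, there is a constant $C$ such that for all $m\ge0$
\[
\inf K_m\ge2m(c_--\eta)-C,\qquad \sup K_m\le2m(c_++\eta)+C,\qquad \dim K_m\le Ce^{\eta m}.
\]
\end{cor}
\begin{pf}
Take the model in Proposition~\ref{prop: rotation} for $\eta/d$, and fix $i,j$.
The grading of $\phi^m(V_j)$ takes values between $2m(c_--1-\eta)-C$ and $2m(c_+-1+\eta)+C$,
and its volume is at most $Ce^{\eta m}$.

We use an averaging argument, as in \cite{CGG} (see also \cite{BCJKL}).
Choose functions $u_1,\dots,u_q$ on $V_i$ whose differentials span every cotangent space.
For $s$ in a small closed ball $P\subset\RR^q$, let $V_i^s$ be the graph of $\sum_as_adu_a$ in a
Weinstein neighborhood of $V_i$. These are exact perturbations of $V_i$ with uniformly bounded
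gradings, and the evaluation map $P\times V_i\longrightarrow M$ is a submersion.
By Sard's theorem $V_i^s$ is transverse to $\phi^m(V_j)$ for almost all $s$, and by the coarea
formula
\[
\int_P\#\left(V_i^s\cap\phi^m(V_j)\right)ds\le C'\,{\rm vol}\left(\phi^m(V_j)\right)
\]
with $C'$ independent of $m$. This gives the bound on the dimension.
The bounds on the degrees follow from \eqref{eq: index} and the shift in \eqref{eq: HK}.
\qed\end{pf}

\section{Serre dimension and the dimension of the Frobenius structure}\label{sec: Serre}

\subsection{Serre functor and the monodromy}

\begin{prop}\label{prop: triangle}
For every $m\ge0$, there is a long exact sequence
\begin{equation}\label{eq: LES}
\cdots\longrightarrow K_m^{k-1}\longrightarrow H_{m+1}^k\longrightarrow H_m^k
\longrightarrow K_m^k\longrightarrow\cdots.
\end{equation}
\end{prop}
\begin{pf}
Let $\iota:\D^b\A\longrightarrow\D^b\B$ be the functor induced by the inclusion, and $\iota^*$
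its right adjoint, the restriction of modules. Since $\cS=-\otimes_\A\A^\vee$,
Proposition~\ref{prop: Seidel}~(3) gives an exact triangle
\begin{equation}\label{eq: unit}
P\longrightarrow\iota^*\iota P\longrightarrow\cS P[-d]\longrightarrow P[1],\qquad P\in\D^b\A.
\end{equation}
For $Q\in\D^b\B$, expanding the iterated cone $T_{V_1}\cdots T_{V_\mu}(Q)$ gives $Q$ together
with the terms
\[
\hom_\B(V_{i_l},Q)\otimes\hom_\B(V_{i_{l-1}},V_{i_l})\otimes\dots\otimes
\hom_\B(V_{i_1},V_{i_2})\otimes V_{i_1}[l],\qquad i_1<\dots<i_l.
\]
These terms form the shifted reduced bar complex computing $\iota\iota^*Q$.
Thus $T_{V_1}\cdots T_{V_\mu}(Q)$ is the cone of the counit $\iota\iota^*Q\longrightarrow Q$.
For $Q=\iota P$, the counit splits the image of \eqref{eq: unit} under $\iota$, and hence its
cone is $\iota\cS P[1-d]$. By Proposition~\ref{prop: Seidel}~(1), (2) and induction on $m$,
\[
\iota\cS^mG\cong\phi^mV[m(d-1)].
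\]
Now apply $\Hom^*(G,-)$ to \eqref{eq: unit} with $P=\cS^mG$, and shift by $[-nm]$.
Since $d=n-1$, the three terms become $H_m$, $K_m$ and $H_{m+1}[1]$.
\qed\end{pf}

\begin{cor}\label{cor: entropy}
We have $h_0(\cS)=0$ and $\lS\D_f\ge n-2c_+$. Moreover,
\begin{equation}\label{eq: slope}
\lim_{m\to\infty}\frac{\inf H_m}m=n-\uS\D_f.
\end{equation}
\end{cor}
\begin{pf}
By \eqref{eq: LES}, we have $1\le\dim H_m\le\dim H_0+\sum_{l<m}\dim K_l$ and
$\sup H_{m+1}\le\max\{\sup H_m,\sup K_m+1\}$.
The statements follow from Corollary~\ref{cor: K} and Lemma~\ref{lem: linear}.
\qed\end{pf}

\subsection{Suspension and the upper bound}

\begin{prop}\label{prop: upper}
We have $\uS\D_f\le n-2\,\lct(f)$.
\end{prop}
\begin{pf}
We begin with a weaker statement.
\begin{lem}\label{lem: dichotomy}
Either $\uS\D_f=n$ or $\uS\D_f\le n-2\,\lct(f)$.
\end{lem}
\begin{pf}
Since $c_->0$, Corollary~\ref{cor: K} shows that $\inf K_m\to+\infty$.
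By \eqref{eq: LES}, the numbers $\inf H_m$ are bounded from below, and for each fixed $k$ the map
$H_{m+1}^k\longrightarrow H_m^k$ is bijective for large $m$. Denote by $H_\infty^k$ the stable value.

If $H_\infty^k\ne0$ for some $k$, then $\inf H_m$ is bounded, and \eqref{eq: slope} gives
$\uS\D_f=n$.

Suppose that $H^k_\infty=0$ for all $k$. If $K_l^k=0$ for all $l\ge m$, then the maps
$H^k_{l+1}\longrightarrow H_l^k$, $l\ge m$, are surjective, and so $H_m^k=0$.
Therefore, for $0<\eta<c_-$,
\[
\inf H_m\ \ge\ \min_{l\ge m}\,\inf K_l\ \ge\ 2m(c_--\eta)-C.
\]
Letting $\eta\to0$, we obtain $n-\uS\D_f\ge2c_-$ from \eqref{eq: slope}.
\qed\end{pf}

\begin{lem}\label{lem: suspension}
Let $f^\sigma(x,y):=f(x)-y^2$. Then $\D_{f^\sigma}\cong\D_f$.
\end{lem}
\begin{pf}
If ${\rm char}\,\KK\ne2$, this is contained in \cite[Theorem~6.4]{Se4}.
In characteristic two, where no signs intervene, we use the standard argument by the open
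mapping theorem.

Recall the geometry from \cite[Section~6]{Se4}. The coordinate $y$ defines a Lefschetz fibration
on the fiber $M^\sigma$ of the suspended Morsification, and its fiber over $0$ is $M$.
The vanishing cycle $V_i^\sigma$ is the matching cycle over the preimage $\gamma_i^\sigma$ of the
$i$-th vanishing path under the double cover branched at the base point, and
$V_i^\sigma\cap M=V_i$. The arcs $\gamma_i^\sigma$ meet only at $0$. Their tangent lines at $0$
turn clockwise as $i$ increases, through a total angle less than $\pi$.

After a perturbation we may assume that the $V_i$ are in general position. Then
$V_i^\sigma\cap V_j^\sigma=V_i\cap V_j$ for $i<j$. The tangent lines can be graded so that the
base direction contributes $0$ to the degree of each of these generators.
Compute the directed category with almost complex structures which make $y$ holomorphic and
restrict to regular choices on $M$. For a holomorphic polygon $u$, the function $y\circ u$ has
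boundary values in the tree $\bigcup_i\gamma_i^\sigma$. The complement of this tree in $\CC$ is
connected and unbounded, so $y\circ u$ is constant and $u$ lies in $M$.
The linearized operator in the base direction has index zero. It acts on a line bundle over a
disc, and is therefore bijective. Hence $u$ is regular in $M^\sigma$, and the two directed
$A_\infty$-categories have the same generators and the same structure constants.
\qed\end{pf}

The minimal exponent of $f^\sigma$ is $\alpha_1+1/2$, so $\lct(f^\sigma)>1/2$ by \eqref{eq: lct}.
By Lemma~\ref{lem: suspension} and Lemma~\ref{lem: dichotomy} for $f^\sigma$, either
$\uS\D_f=n+1$ or $\uS\D_f\le n+1-2\,\lct(f^\sigma)<n$. In particular, $\uS\D_f\ne n$.
The proposition now follows from Lemma~\ref{lem: dichotomy} for $f$.
\qed\end{pf}

\subsection{Fixed point Floer cohomology and the lower bound}
In this subsection $\KK=\ZZ/2\ZZ$. For a graded exact symplectomorphism $\psi$ of $M$ which is
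the identity near $\p M$, denote by $HF^*(\psi)$ its fixed point Floer cohomology in the sense of
\cite[Section~4]{Se2}, normalized so that $HF^*({\rm id})=H^*(M)$. We quote two results.

\begin{prop}[{\cite[Theorem~4.2]{Se2}, \cite{MW}}]\label{prop: fixed}
For an exact graded Lagrangian sphere $L\subset M$, there is a long exact sequence
\[
\cdots\longrightarrow HF^k(\tau_L\circ\psi)\longrightarrow HF^k(\psi)\longrightarrow
HF^k(\psi(L),L)\longrightarrow HF^{k+1}(\tau_L\circ\psi)\longrightarrow\cdots.
\]
\end{prop}

\begin{prop}[{\cite[Theorem~1.2 and Corollary~1.3]{Mc}}]\label{prop: McLean}
Let $m>0$. Choose the resolution so that $N_i+N_j>m$ whenever $i\ne j$ and
$E_i\cap E_j\ne\emptyset$, which can be achieved by further blow-ups. Then
\[
\sup HF^*(\phi^m)=2d+2m-2\min\left\{\left.\frac{mA_i}{N_i}\,\right|\,i\ge1,\ N_i\text{ divides }m\right\}.
\]
\end{prop}

\begin{rem}
The degrees in \cite{Mc} are lower than ours by $d+2m$. As a check, for the node $\phi$ is a Dehn
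twist, and Propositions~\ref{prop: fixed} and \ref{prop: McLean} both give
$\sup HF^*(\phi^2)=2$.

McLean works over $\ZZ$. In his spectral sequence each divisor contributes the homology of a
cover of its open part, with $H_0$ in the highest degree, and these highest degrees all have the
same parity. Thus the leftmost nonzero entry of top total degree is free and is not hit by any
differential. The top Floer group therefore has positive rank, and the formula holds over any field.
\end{rem}

\begin{prop}\label{prop: lower}
If $\lct(f)<1$, then $\uS\D_f\ge n-2\,\lct(f)$.
\end{prop}
\begin{pf}
Set $s:=\uS\D_f$ and fix $\eta>0$. Below, $C$ denotes various constants independent of $l$ and $m$.
By \eqref{eq: LES} and \eqref{eq: slope},
\[
\inf K_l\ge\min\{\inf H_l,\ \inf H_{l+1}-1\}\ge(n-s-\eta)l-C.
\]
By \eqref{eq: HK} and Poincar\'e duality, this means that
\begin{equation}\label{eq: open}
\sup HF^*(\phi^lV,V)\le(2-n+s+\eta)l+C.
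\end{equation}

We build $\phi^m$ from the identity by composing with one Dehn twist at a time, and apply
Proposition~\ref{prop: fixed} at each step. The Lagrangian Floer groups which occur are
\[
HF^*(\tau_{V_{i+1}}\cdots\tau_{V_\mu}\phi^lV_i,\,V_i)\cong HF^*(\phi^lV_i,\,W_i),\qquad
W_i:=(\tau_{V_{i+1}}\cdots\tau_{V_\mu})^{-1}V_i,
\]
where $1\le i\le\mu$ and $0\le l<m$. By Proposition~\ref{prop: Seidel}~(2), each $W_i$ is a
twisted complex of $V_1,\dots,V_\mu$, and it does not depend on $l$.
Hence these groups also satisfy the bound \eqref{eq: open}. Since
$\sup HF^*(\tau_L\circ\psi)\le\max\{\sup HF^*(\psi),\ \sup HF^*(\psi(L),L)+1\}$, we obtain
\[
\sup HF^*(\phi^m)\le m\cdot\max\{0,\ 2-n+s+\eta\}+C.
\]

On the other hand, since $c_-<1=A_0/N_0$, we have $c_-=A_i/N_i$ for some $i\ge1$.
If $m$ is a multiple of $N_i$, then Proposition~\ref{prop: McLean} gives
$\sup HF^*(\phi^m)=2d+2m(1-c_-)$. Letting $m\to\infty$, we find that
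\[
0<2(1-c_-)\le\max\{0,\ 2-n+s+\eta\}.
\]
Therefore $s\ge n-2c_--\eta$ for every $\eta>0$.
\qed\end{pf}

\subsection{Main theorem and its consequences}

\begin{thm}\label{thm: main}
Let $f$ be an isolated hypersurface singularity in $n\ge2$ variables, and $\D_f$ its
Fukaya--Seidel category over a field $\KK$.
\begin{enumerate}
\item The Serre functor has zero entropy. More precisely,
\[
h_t(\cS)=\begin{cases}t\cdot\uS\D_f& t\ge0,\\ t\cdot\lS\D_f& t\le0.\end{cases}
\]
\item For any log resolution as in Section~\ref{sec: prelim},
\[
n-2\max_i\frac{A_i}{N_i}\ \le\ \lS\D_f\ \le\ \uS\D_f\ \le\ n-2\,\lct(f).
\]
\item If ${\rm char}\,\KK=2$ and $\alpha_1<1$, then the upper Serre dimension is the dimension of
the Frobenius structure:
\[
\uS\D_f=n-2\alpha_1=\hat c_f.
\]
\end{enumerate}
\end{thm}
\begin{pf}
Statements (1) and (2) follow from Lemma~\ref{lem: linear}, Corollary~\ref{cor: entropy} and
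Proposition~\ref{prop: upper}. For (3), we may assume that $\KK=\ZZ/2\ZZ$, since an extension of
scalars does not change the dimensions of the spaces $H^k_m$.
Then (3) follows from (2), Proposition~\ref{prop: lower} and \eqref{eq: lct}.
\qed\end{pf}

In the next two corollaries, we assume that ${\rm char}\,\KK=2$.

\begin{cor}
For every isolated hypersurface singularity $f$ in $n\ge2$ variables,
\[
\lct(f)=\min\left\{1,\ \frac{n-\uS\D_f}2\right\}.
\]
In particular, two singularities in the same number of variables with equivalent Fukaya--Seidel
categories have the same log canonical threshold.
\end{cor}
\begin{pf}
If $\lct(f)<1$, use Theorem~\ref{thm: main}~(3). If $\lct(f)=1$, use (2).
\qed\end{pf}

\begin{cor}
The equality $\uS\D_f=\hat c_f$ holds for every singularity of corank at most two, and for every
singularity of corank three which is neither simple elliptic nor a cusp.
\end{cor}
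\begin{pf}
Both sides are invariant under suspension by Lemma~\ref{lem: suspension}, and both vanish for the
node. All other plane curve singularities have $\alpha_1<1$. In three variables, the
singularities with $\alpha_1\ge1$ are the simple, the simple elliptic and the cusp singularities,
and the simple ones have corank at most two.
\qed\end{pf}

\begin{rem}
The categories in Theorem~\ref{thm: main}~(3) are in general not fractional Calabi--Yau.
For example, $f=x^7+x^3y^3+y^7$ has $\lct(f)=1/3$, so that $h_t(\cS)=4t/3$ for $t\ge0$.
Its monodromy has a Jordan block of size two, and hence $\cS$ has infinite order on $K_0(\D_f)$.
\end{rem}

\begin{rem}
The proof suggests an explanation of the discrepancy found in \cite{NST}. Two kinds of growth
rates of $\cS$ appeared above: the numbers $n-2A_i/N_i$, and the number $n$, which comes from the
stable part $H_\infty$ in Lemma~\ref{lem: dichotomy}. For a germ the stable part vanishes.
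For the $\wp$-function with the form $dz$, the pole has $N=-2$ and $A=1$, and $n=1$, so that the
two numbers are $2$ and $1$. By \cite{CES}, these are exactly the upper and the lower Serre
dimension of the nodal quiver. Thus the dimension $1$ of the Frobenius structure in \cite{NST}
is the {\it lower} Serre dimension. We expect the same for all tame functions, but we do not
prove this.
\end{rem}

\section{Appendix}\label{sec: appendix}
\subsection{Proof of Lemma~\ref{lem: local}}
Cover the compact set $g^{-1}(0)\cap\pi^{-1}(B)$ by finitely many relatively compact charts of
the following kind. The coordinates are $(z_i)_{i\in I}$ and $(z_j)_{j\in J}$, where
$I\subset\{0,\dots,r\}$ is nonempty, $E_i=\{z_i=0\}$ for $i\in I$, and the other divisors do not
meet the closure of the chart. Moreover,
\[
g=\prod_{i\in I}z_i^{N_i},\qquad \pi^*dx=u\prod_{i\in I}z_i^{A_i-1}dz
\]
with a unit $u$. For small $\delta$, these charts cover $\bigcup_\theta M_\theta$.

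Fix a point $x$ with $|g(x)|=\delta$ in one of them. Set $L_i:=\ell_i(x)$ and
$L:=\max_{i\in I}L_i$. Since $\sum_{i\in I}N_iL_i=2|\log\delta|+O(1)$, the number $L$ is
comparable to $|\log\delta|$. Near $x$, we use the holomorphic coordinates
\[
\zeta_i:=\frac1{L_i}\log\frac{z_i}{z_i(x)}\quad(i\in I),\qquad
\zeta_j:=z_j-z_j(x)\quad(j\in J).
\]
All derivatives below are taken with respect to $\zeta$ and $\overline\zeta$ at $x$, and all
constants are independent of $x$ and $\delta$.

\medskip\noindent{\it The metric.}
We have $z_i=z_i(x)e^{L_i\zeta_i}$ and $|z_i(x)|=O(e^{-L_i/2})$. Hence a fixed smooth function on
the closure of the chart has bounded derivatives of order at most three. Those which involve
$\zeta_i$ or $\overline\zeta_i$, $i\in I$, are $O(L_i^3e^{-L_i/2})=O(1/L_i)$.
Writing $\ell_i=-\log|z_i|^2+u_i$ with $u_i$ smooth, we have
\[
q_i:=\frac{\ell_i}{L_i}=1-\zeta_i-\overline\zeta_i+\frac{u_i-u_i(x)}{L_i}.
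\]
Up to a pluriharmonic function, $\rho$ is the sum of a fixed smooth function and
$-\kappa\sum_{i\in I}\log q_i$. It follows that the matrix
$h=(\p^2\rho/\p\zeta_a\p\overline\zeta_b)$ of $\omega$ and its first derivatives are bounded, and that
\begin{equation}\label{eq: row}
h_{i\overline b}=\kappa\,\delta_{ib}+O(1/L_i)\qquad\text{for }i\in I\text{ and all }b,
\end{equation}
where $\delta_{ib}$ is the Kronecker delta.
At $x$ we have $d\zeta_i=-\p\ell_i/\ell_i+\p u_i/L_i$ and $d\zeta_j=dz_j$. By
\eqref{eq: positivity}, these covectors have bounded norm with respect to $\omega$, so $h^{-1}$
is bounded as well. Multiplying \eqref{eq: row} by $h^{-1}$, we obtain
\begin{equation}\label{eq: dual}
\langle d\zeta_i,d\zeta_b\rangle=\kappa^{-1}\delta_{ib}+O(1/L_i)\qquad\text{for }i\in I\text{ and all }b.
\end{equation}

\medskip\noindent{\it The vector field.}
The form $\xi=\sum_{i\in I}N_iL_i\,d\zeta_i$ has constant coefficients, and $|\xi|$ is comparable
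to $L$. By \eqref{eq: Z}, the components of $X$ and their first derivatives are $O(1/L)$.
Together with the bounds on $h$, this proves \eqref{eq: norm}.

For $i\in I$, the equation \eqref{eq: dual} yields
\[
\frac{\langle N_iL_i\,d\zeta_i,\,\xi\rangle}{|\xi|^2}
=\frac{\kappa^{-1}N_i^2L_i^2}{|\xi|^2}+O(1/L).
\]
The left-hand sides add up to $1$, and the first terms on the right are positive. Therefore
\begin{equation}\label{eq: weights}
Z(\log z_i)=\sqrt{-1}\,\frac{w_i}{N_i}+O(1/L),\qquad
w_i:=\frac{N_i^2L_i^2}{\sum_{a\in I}N_a^2L_a^2}.
\end{equation}
We set $w_i:=0$ for $i\notin I$.

\medskip\noindent{\it The volume form.}
In the coordinates $\zeta$, the fibers of $g$ are parallel affine hyperplanes, and
\[
\Omega=\frac{\pi^*dx}{g\,\xi}=\frac ug\prod_{i\in I}z_i^{A_i}\cdot\Omega_0,
\]
where $\Omega_0$ is a volume form on these hyperplanes with constant coefficients.
The logarithmic derivative of $\Omega_0(v_1,\dots,v_d)$ does not depend on the basis of the
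Lagrangian plane, so we may assume that the basis is orthonormal at $x$.
Then $|\Omega_0(v_1,\dots,v_d)|$ is the largest value of $|\Omega_0|$ on $d$ unit vectors.
Since $dv_a/d\theta=DX(v_a)=O(1/L)$, this logarithmic derivative is $O(1/L)$.
We also have $Z(\log u)=O(1/L)$ and $Z(\log g)=\sqrt{-1}$. Hence, by \eqref{eq: weights},
\[
\frac d{d\theta}\log\Omega(v_1,\dots,v_d)
=\sqrt{-1}\left(\sum_{i\in I}w_i\frac{A_i}{N_i}-1\right)+O(1/L).
\]
The imaginary part of this equation is \eqref{eq: speed}.
\qed

\end{document}
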